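\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\dimAN}{\dim_{\mathrm{AN}}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}
\title{Asymptotic dimension of CAT(0) manifolds in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a geodesic space with a Lipschitz geodesic combing and an
injective continuous map into a $3$-manifold has Assouad--Nagata
dimension at most $3$. This extends a theorem of Papasoglu and Swenson.
We then show that no such theorem holds in higher dimensions, even for
smooth metrics: for every $n\geq4$ there is a complete Riemannian metric
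on $\R^n$, of sectional curvature at most $-1$, which has infinite
asymptotic dimension and does not coarsely embed in Hilbert space.
\end{abstract}
\maketitle

\section{Introduction}

Gromov's asymptotic dimension \cite{G1} and its linearly controlled
version, the Assouad--Nagata dimension, measure how efficiently a metric
space can be covered by bounded sets. One has
\[
\dimAN X<\infty\ \Longrightarrow\ \asdim X<\infty\ \Longrightarrow\
X\text{ coarsely embeds in Hilbert space}.
\]
This paper determines the dimensions in which nonpositive curvature
forces a manifold to have these properties.

Hadamard manifolds which are homogeneous, or have pinched negative
curvature, have finite Assouad--Nagata dimension \cite{LS}. Without such
assumptions, results have been confined to low dimensions. Building on
the work of Fujiwara--Papasoglu \cite{FP} on planar spaces, J{\o}rgensen
and Lang \cite{JL} proved that $\dimAN X=3$ for Hadamard $3$-manifolds.
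Papasoglu and Swenson \cite{PS} obtained $\dimAN X\leq3$ for all
$3$-manifolds with a proper metric and a convex geodesic bicombing. Our
first result requires neither properness nor convexity, and the space
need not be a manifold.

\medskip
\noindent
{\bf Theorem \ref{thm:three}.}
{\em Let $X$ be a geodesic space with a $\lambda$-Lipschitz geodesic
combing. If $X$ has an injective continuous map into a $3$-manifold,
then $\dimAN X\leq3$, with a constant depending only on $\lambda$.}
\medskip

The map into a $3$-manifold cannot be replaced by a bound on the
topological dimension, as Stadler's $3$-dimensional CAT(0) examples
\cite{St} show. Our main result is that in dimension four even the
weakest of the three properties fails, and does so for smooth metrics.

\medskip
\noindent
{\bf Theorem \ref{thm:main}.}
{\em For every $n\geq4$ there is a Hadamard $n$-manifold $M$, of
sectional curvature at most $-1$, which does not coarsely embed in
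Hilbert space. In particular,
\[
\asdim M=\dimAN M=\infty.
\]}

\noindent
{\bf Corollary \ref{cor:all}.}
{\em For $n\geq1$ the following are equivalent:
\begin{enumerate}
\item $n\leq3$;
\item every metric $n$-manifold with a convex geodesic bicombing has
finite Assouad--Nagata dimension;
\item every Hadamard $n$-manifold has finite asymptotic dimension;
\item every Hadamard $n$-manifold coarsely embeds in Hilbert space.
\end{enumerate}}
\medskip

To our knowledge, no Hadamard manifold of infinite asymptotic or
Assouad--Nagata dimension was known in any dimension. There are singular
CAT(0) spaces \cite{Ko}, and universal covers of closed aspherical
manifolds \cite{Sap}, which fail to embed in Hilbert space because they
contain expanders. That route is not available here, since Hadamard
manifolds contain no expanders \cite{G2,Sh}. The obstruction we use is of
the relative kind studied by Arzhantseva and Tessera \cite{AT}.

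The curvature of our examples is unbounded below, as it must be by
\cite{LS}. We do not settle the question of finite asymptotic dimension
for Hadamard manifolds of bounded curvature, or for CAT(0) groups.
Peteranderl and Stadler \cite{PeS} have recently shown that CAT(0) groups
have Property~A, and hence coarsely embed in Hilbert space.

\subsection{Proof outline}
Theorem~\ref{thm:three} follows the scheme of \cite{JL,PS}: one covers
spheres, then annuli, then the whole space. The new point is that the
spheres need not be identified topologically. It is enough that the
finite graphs in them are planar, and this follows from the
Conway--Gordon--Sachs theorem on linked cycles.

For Theorem~\ref{thm:main} we prescribe the distance spheres of a
$4$-manifold. Consider an increasing path of metrics on $S^3$ which
starts at a round metric and has curvature less than $1$. If it is
traversed slowly enough, it describes the rescaled distance spheres of a
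negatively curved ball. Slowly varying cross-sections were used in a
similar way by Farrell--Jones \cite{FJ} and Ontaneda \cite{On}. The
problem is to create complicated geometry at a small scale $\eps$ while
only expanding the metric, under an upper curvature bound independent of
$\eps$.

The basic move starts from a surface in $S^3$ with a product
neighbourhood. We open a wedge along a subsurface, much as one increases
a cone angle in \cite{GT}. The double of the subsurface then appears as
a totally geodesic surface. It can be given a product neighbourhood, so
the move can be repeated, and the curvature bound does not deteriorate.
Starting from one pair of pants, we obtain surfaces modelled on graphs
with edges of length about $\eps$, girth greater than $1/\eps$ and
average degree greater than $5/2$.

Finally, we put half twists in the normal planes of some of the edges.
This realises any prescribed double cover of the graph, with its two
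sheets far apart. For a suitable cover, no Lipschitz map to Hilbert space
can keep the sheets apart.

\section{Preliminaries}

A family of subsets of a metric space $X$ is {\em $(k,s)$-disjoint} if
it is a union of $k$ subfamilies, its colours, in each of which distinct
members are at distance at least $s$. It is {\em $D$-bounded} if its
members have diameter at most $D$. We have $\asdim X\leq n$ if for every
$s>0$ there is an $(n+1,s)$-disjoint, $D(s)$-bounded cover, for some
finite $D(s)$. If one can take $D(s)=cs$, then $\dimAN X\leq n$ with
constant $c$.

A map $\Phi$ is a {\em coarse embedding} if
\[
\rho_-(d(x,y))\leq d(\Phi(x),\Phi(y))\leq\rho_+(d(x,y))
\]
for nondecreasing functions $\rho_\pm$ tending to infinity. Spaces of
finite asymptotic dimension coarsely embed in Hilbert space
\cite[Theorem~43]{BD}.

\begin{Thm}[{\cite[Proposition 1, Theorems 1 and 2]{JL}}]\label{thm:JL}
\leavevmode
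\begin{enumerate}
\item[(a)] A geodesic space with an injective continuous map into $\R^2$
has $\dimAN\leq2$, with a universal constant $c_0$.
\item[(b)] Let $f:X\to\R$ be $1$-Lipschitz. If every set
$f^{-1}([r,r+s))$ has a $(3,s)$-disjoint, $cs$-bounded cover, then
$\dimAN X\leq3$, with a constant depending only on $c$.
\end{enumerate}
\end{Thm}

Riemannian metrics are smooth, $K$ denotes sectional curvature, and
cutoff functions are smooth with values in $[0,1]$. We use the following
standard consequences of the Gauss, Codazzi and Riccati equations.

Let $G=dr^2+G_r$ and $W=\frac12G_r^{-1}\partial_rG_r$. Every tangent
plane has an orthonormal basis $X$, $aY+b\partial_r$, with $X,Y$
orthonormal and tangent to a level of $r$. Its curvature is
\begin{equation}\label{eq:radial}
a^2\bigl(K_{G_r}(X,Y)-\det W|_{X,Y}\bigr)
-b^2\langle(\partial_rW+W^2)X,X\rangle+2ab\,E,
\end{equation}
where $|E|\leq2|\nabla^{G_r}W|$ and $W|_{X,Y}$ is the restriction of the
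form $\langle W\cdot,\cdot\rangle$ to the span of $X,Y$. In particular,
if $K(g)\leq1$, then $dr^2+f(r)^2g$ has $K\leq-1$ provided that
\begin{equation}\label{eq:warp}
f''\geq f\qquad\text{and}\qquad f'^2-f^2\geq1.
\end{equation}
For increasing $f$, the first inequality makes $f'^2-f^2$ nondecreasing.

Next let $(\Sigma,h)$ be a surface and let $w(x,\theta)>0$. In the metric
$h+w^2d\theta^2$ the levels of $\theta$ are totally geodesic, and
\begin{equation}\label{eq:lapse}
K(h)\leq\kappa,\quad \Hess_hw\geq-\kappa wh
\quad\Longrightarrow\quad K(h+w^2d\theta^2)\leq\kappa.
\end{equation}
No derivatives of $w$ in $\theta$ enter here.

We also need a smooth maximum. Fix a smooth convex function $\Theta$ with
$\Theta(u)=1$ for $u\leq3/4$ and $\Theta(u)=u$ for $u\geq5/4$. For
functions $f_1>0$ and $f_2$ put
\[
f_1\vee f_2=f_1\,\Theta(f_2/f_1)\geq\max\{f_1,f_2\}.
\]
This expression is convex, homogeneous of degree one and nondecreasing
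in each variable. By the chain rule and Euler's identity, $f_1\vee f_2$
satisfies an inequality $\Hess f\geq\kappa fh$, with $\kappa\in\R$,
whenever $f_1$ and $f_2$ do. The inequality for $f_2$ is needed only
where $f_2>0$.

\section{Combable spaces in 3-manifolds}

\begin{Def}
A {\em $\lambda$-Lipschitz geodesic combing} of $X$ consists of a point
$p$ and constant speed geodesics $\sigma_x:[0,1]\to X$ from $p$ to $x$,
for $x\in X$, such that
$d(\sigma_x(t),\sigma_y(t))\leq\lambda d(x,y)$ for all $x,y,t$.
\end{Def}

A convex geodesic bicombing gives such a combing with $\lambda=1$. The
map $(x,t)\mapsto\sigma_x(t)$ is continuous, so $X$ is contractible. We
write $|x|=d(p,x)$ and $S_R=\{x:|x|=R\}$.

\begin{Lem}\label{lem:planar}
If $X$ is a geodesic space with such a combing and with an injective
continuous map into a $3$-manifold $N$, then every finite graph embedded
in $S_R$, $R>0$, is planar.
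\end{Lem}
\begin{proof}
After attaching a collar and lifting to the universal cover, we may
assume that $N$ is simply connected and has no boundary. Thus disjoint
cycles in $N$ have a linking number mod $2$.

Let $H$ be $K_6$ or $K_{3,3,1}$. By \cite{CG,Sa}, for any tame embedding
of $H$ in $\R^3$ the sum of the linking numbers of all pairs of disjoint
cycles is odd. The same holds in $N$. Indeed, an embedding is homotopic
to one in a chart, a generic homotopy changes linking numbers only when
two edges cross, and, as in $\R^3$, each crossing changes an even number
of summands.

Suppose that $S_R$ contains a topological copy $H_0$ of $K_5$ or
$K_{3,3}$. Joining its vertices to $p$ along the combing gives a map of
$H$ into $X$ under which disjoint edges have disjoint images. Of any two
disjoint cycles of $H$, one is a triangle formed by $p$ and an edge $e$
of $H_0$, and the other lies in $H_0\setminus e$. The triangle bounds the
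singular disc $\{\sigma_x(t):x\in e\}$, which meets $S_R$ only in $e$.
So all the linking numbers in $N$ vanish, and they still vanish for a
nearby tame embedding. This is a contradiction, and Kuratowski's theorem
applies.
\end{proof}

\begin{Thm}\label{thm:three}
Let $X$ be a geodesic space with a $\lambda$-Lipschitz geodesic combing.
If $X$ has an injective continuous map into a $3$-manifold, then
$\dimAN X\leq3$, with a constant depending only on $\lambda$.
\end{Thm}
\begin{proof}
We apply Theorem~\ref{thm:JL}(b) to the function $|x|$. Let
$Z=\{r\leq|x|<r+s\}$. If $r\leq s$, then $Z$ has diameter at most $4s$.
Otherwise put $R=r-s/2$ and $\pi(x)=\sigma_x(R/|x|)$ for $|x|\geq R$.
Comparing $\pi(x)$ and $\pi(y)$ with $\sigma_y(R/|x|)$ shows that $\pi$
is $(\lambda+1)$-Lipschitz. It moves points of $Z$ by at most $3s/2$.

Let $Z_0\subset Z$ be finite and put $s'=(\lambda+1)s$. For $x,y\in Z_0$
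with $d(x,y)<s$, a geodesic from $x$ to $y$ lies in $\{|z|\geq R\}$, and
projects to a path in $S_R$ of length less than $s'$. Let $Y$ be the
union of $\pi(Z_0)$ and one such path for each pair. Each component of
$Y$ is compact in its length metric, and hence geodesic.

There is a finite graph $G\subset Y$ which contains $\pi(Z_0)$ and, for
each of these pairs, a $Y$-geodesic from $\pi(x)$ to $\pi(y)$. To see
this, add the geodesics one at a time, keeping all edges geodesic. For
each existing edge in turn, replace the part of the new geodesic between
its first and last points on that edge by a segment of the edge. The
result is a geodesic which meets the existing graph in finitely many arcs
and points.

By Lemma~\ref{lem:planar} and Theorem~\ref{thm:JL}(a), each component of
$G$ has a $(3,s')$-disjoint, $c_0s'$-bounded cover in its length metric.
For $x\in Z_0$ choose a member containing $\pi(x)$, and give $x$ its
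colour. Points of the same colour at distance less than $s$ have the same
chosen member. So every monochromatic chain with steps less than $s$ has
diameter at most $c_0s'+3s$.

By compactness of $\{1,2,3\}^Z$, all of $Z$ has a colouring with this
property. The classes of points joined by such chains form a
$(3,s)$-disjoint, $(c_0(\lambda+1)+3)s$-bounded cover of $Z$.
\end{proof}

\section{Almost increasing deformations}

\begin{Def}
Let $\kappa>0$. A {\em $\kappa$-deformation} on a closed manifold is a
finite concatenation of smooth paths $g_t$, $0\leq t\leq1$, of metrics
with $K<\kappa$. The {\em loss} of one such path is the least $a\geq0$
with $\partial_tg_t\geq-ag_t$ for all $t$. The loss of a concatenation is
the sum of the losses.

A {\em neck} over a closed Riemannian manifold $(\Sigma,h)$ is an open
set isometric to $(\Sigma\times(-T,T),h+d\theta^2)$, for some $T>0$.
\end{Def}

By increasing $d\theta^2$ to $w(\theta)^2d\theta^2$ on a compact
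subinterval, we can lengthen a neck as much as we wish. This has no loss
and preserves the curvature bound.

The next lemma is an instance of Gromov's local flexibility; see
\cite{BH}.

\begin{Lem}\label{lem:neck}
Let $\Sigma$ be a closed, two-sided, totally geodesic hypersurface in
$(N,g)$, with induced metric $h$, and let $K(g)<\kappa$. There are
$\kappa$-deformations of arbitrarily small loss from $g$ to metrics
arbitrarily $C^0$-close to $g$ in which $\Sigma$ is the middle level of a
neck over $(\Sigma,h)$.
\end{Lem}
\begin{proof}
Write $g=h_\theta+d\theta^2$ near $\Sigma$, and put $g'=h+d\theta^2$.
These metrics have the same $1$-jet along $\Sigma$, and $K(g')<\kappa$ by
the Gauss equation. Let $\beta_0$ be a cutoff equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
$\beta(\theta)=\beta_0(\log|\theta|/\log\delta)$. Then $\beta=1$ near
$0$, $\beta=0$ for $|\theta|\geq\delta$, and $\theta\beta'$,
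$\theta^2\beta''$ tend uniformly to $0$ as $\delta\to0$.

Let $g_t=g+t\beta(g'-g)$. Since $g'-g$ vanishes to second order along
$\Sigma$, the $2$-jet of $g_t$ at $(x,\theta)$ differs by $o(1)$ from
that of $(1-c)g+cg'$ at $(x,0)$, where $c$ is the constant
$t\beta(\theta)$. The curvature tensor of the latter metric at $(x,0)$ is
$(1-c)R_g+cR_{g'}$. Hence $K(g_t)<\kappa$ for small $\delta$. Both the
loss and $|g_1-g|$ are $O(\delta^2)$.
\end{proof}

\begin{Lem}\label{lem:slow}
Suppose that $K(g)<\kappa$ and that $g$ has a neck over $(\Sigma,h_0)$.
Given a $\kappa$-deformation from $h_0$ to $h_1$, there is a
$\kappa$-deformation, with no greater loss, from $g$ to a metric with a
neck over $(\Sigma,h_1)$.
\end{Lem}
\begin{proof}
It suffices to treat one smooth path $h_t$. Lengthen the neck to
$\Sigma\times(-T,T)$ and use $h_{t\chi(\theta/T)}+d\theta^2$, where
$\chi$ is a cutoff supported in $(-1,1)$ and equal to $1$ near $0$. As
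$T\to\infty$, the $2$-jets approach those of the products
$h_{t'}+d\theta^2$, $0\leq t'\leq1$, uniformly.
\end{proof}

For $0<b<\delta$ let $V(b,\delta)$ be the subset of the Euclidean
$(x,y)$-plane given in polar coordinates by
\[
b/2<r<\delta,\qquad-\tfrac1{200}<\alpha<\pi+\tfrac1{200}.
\]
Fix an even cutoff $\zeta$ with $\zeta(x)=1$ for $|x|\leq\delta/2$ and
$\zeta(x)=0$ for $|x|\geq3\delta/4$. For small $b$, the curve
$y=b\zeta(x)$ joins the rays $\alpha=0$ and $\alpha=\pi$ inside
$V(b,\delta)$.

\begin{Lem}\label{lem:bend}
Given $\kappa,\delta,\eta>0$, the following holds for all small enough
$b$. Suppose that $K(g)<\kappa$ and that $(N,g)$ contains an open set
isometric to $C\times V(b,\delta)$, where $C$ is a finite set or a finite
union of circles. Then there is a $\kappa$-deformation of loss less than
$\eta$, which changes $g$ by $O(b)$ and only over $|x|\leq3\delta/4$,
after which $C\times\{y=b\zeta(x)\}$ is totally geodesic. Its induced
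metric is the product of the metric of $C$ and $dx^2$.
\end{Lem}
\begin{proof}
Let $\xi(y)$ be a cutoff supported in $|y|\leq\delta/1000$ and equal to
$1$ near $0$. Put
\[
g_t=g+t\xi(y)\bigl((dy-b\zeta'(x)dx)^2-dy^2\bigr).
\]
The perturbation is supported over two fixed flat rectangles in
$V(b,\delta)$ and is $O(b)$ in $C^2$. Near the curve, the planar factor
of $g_1$ is $dx^2+(d(y-b\zeta))^2$.
\end{proof}

\section{Doubling surfaces in the 3-sphere}

Let $(Q,h)$ be a compact surface with geodesic boundary and $K<1$, and
let $\varrho$ be the distance from $\partial Q$. A {\em short chord} is a
geodesic arc of length at most $2$ which meets $\partial Q$ exactly at
its ends. The boundary has no focal points at distance less than $\pi/2$.
The usual argument at a nearest cut point therefore shows that either $Q$
has a simple short chord orthogonal to $\partial Q$ at both ends, or
$\{\varrho\leq1\}$ is an embedded normal collar. In the second case
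Riccati comparison gives
\begin{equation}\label{eq:hess}
\Hess\varrho\geq-\tan\varrho\,(h-d\varrho^2)
\qquad\text{on }\{\varrho\leq1\}.
\end{equation}

Fix a smooth nondecreasing function $F$ on $[0,\infty)$ with
$F(\varrho)=\varrho$ on $[0,1/4]$ and $F$ constant on $[3/4,\infty)$. Fix
$A>2$ such that
\[
|F''|\leq(A-1)F,\qquad F'\tan\varrho\leq(A-1)F\qquad\text{on }[0,1].
\]
The constant $A$ stays fixed for the rest of the paper.

\begin{Lem}\label{lem:double}
Let $g$ be a metric on $S^3$ with $K<A$ and with a neck over
$(\Sigma,h)$, where $K(h)<1$. Let $Q\subset\Sigma$ be a compact
subsurface which has a flat product collar $\partial Q\times[0,\delta)$
and has no short chords. Then there are $A$-deformations of arbitrarily
small loss from $g$ to metrics with a neck over the Riemannian double of
$Q$.
\end{Lem}
\begin{proof}
We may assume that $\delta\leq1/4$. By \eqref{eq:hess}, the function
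$\varphi=F(\varrho)$ is smooth on $Q$ and satisfies
$\Hess\varphi\geq-(A-1)\varphi h$. Choose $b$ small enough for
Lemma~\ref{lem:bend}. Let the neck be $\Sigma\times(-T,T)$, and choose
$k>\max\{3/b,8/T\}$. Put $w=1\vee k\varphi$ on $Q$ and $w=1$ on the rest
of $\Sigma$. Then $w$ is smooth, $w\geq1$ and $\Hess w\geq-(A-1)wh$.

Let $\chi$ be a cutoff supported in $(-T,T)$ and equal to $1$ on
$[-T/2,T/2]$. On the neck put
\[
g_t=h+\bigl(1-t\chi(\theta)+t\chi(\theta)w\bigr)^2d\theta^2.
\]
This path is nondecreasing, and by \eqref{eq:lapse} it is an
$A$-deformation.

Set $\alpha=k\theta$. Where $\varrho>b/2$ and $|\alpha|<4$ we have
$g_1=h+\varphi^2d\alpha^2$. Over the collar this is the product of
$\partial Q$ with the flat metric $d\varrho^2+\varrho^2d\alpha^2$, so it
contains $\partial Q\times V(b,\delta)$. Apply Lemma~\ref{lem:bend}
there. The two sheets
\[
\{\varrho\geq3\delta/4\}\times\{\alpha=0,\pi\},
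\]
together with $\partial Q\times\{y=b\zeta(x)\}$, now form a closed
embedded totally geodesic surface. It is isometric to the double of $Q$,
with $|x|$ corresponding to $\varrho$. Like every closed surface in
$S^3$ it is two-sided, so Lemma~\ref{lem:neck} completes the proof.
\end{proof}

We next construct the surface from which the doubling starts.

\begin{Lem}\label{lem:pants}
For every $b_0>0$ there is a $1$-deformation of loss less than $1/2$
from the round $2$-sphere of radius $2$ to a sphere made of a pair of
pants $P$ with boundary curves $c_1,c_2,c_3$, three flat cylinders
$c_i\times[0,3]$, and three discs, such that:
\begin{enumerate}
\item[(i)] $P$ is a flat product near $\partial P$, and each $c_i$ has
length greater than $4$;
\item[(ii)] there are points $o\in P$ and $o_i\in c_i$ with
$d_P(o,o_i)\leq b_0$;
\item[(iii)] there is a $2$-Lipschitz function $D:P\to[0,\infty)$ with
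$D(o)=0$, whose restriction to $c_i$ is an even function of the signed
arclength $u$ from $o_i$ and is at least $\min\{|u|,1\}$;
\item[(iv)] no short chord of $P$ has both ends on the same $c_i$.
\end{enumerate}
\end{Lem}
\begin{proof}
The round metric is $dr^2+f_0^2d\alpha_0^2$, with $f_0=2\sin(r/2)$ and
$0\leq r\leq2\pi$. Fix a small $\delta>0$ and a smooth function $\phi$,
symmetric about $r=\pi$, with
\[
\phi(r)=r\text{ on }[0,2\delta],\qquad
\tfrac9{10}f_0\leq\phi\leq3,\qquad\phi''\geq-\phi/2.
\]
One obtains $\phi$ by solving $\phi''=-q\phi$, where $q$ vanishes on
$[0,2\delta]$ and increases on $[2\delta,3\delta]$ to a constant near
$1/4$, chosen so that $\phi'(\pi)=0$.

Define $\beta$ by $2\pi\beta=3(\pi+\frac1{100})$. Let $b$ be very small,
and put
\[
r_1=b/20,\qquad f_1=f_0\vee\beta(\phi-r_1).
\]
Then $f_1\geq f_0$ and $f_1''\geq-\frac34f_1$. Moreover $f_1=f_0$ near
the poles, and $f_1=\beta(\phi-r_1)$ on $[7r_1,2\pi-7r_1]$. Linear
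interpolation from $f_0$ to $f_1$ gives a $1$-deformation with no loss.

The region $b/2<r-r_1<\delta$ is now part of a flat cone of angle
$3(\pi+\frac1{100})$. So it contains three disjoint copies of
$V(b,\delta)$. Apply Lemma~\ref{lem:bend} to them and to their mirror
images at the other pole. Joining the resulting curves along meridians
gives three disjoint simple closed geodesics $c_i$, of length nearly
$4\pi$. Let $P$ be the pair of pants between them. Apply
Lemma~\ref{lem:neck} to the $c_i$, and lengthen the necks on the side
away from $P$ to obtain the cylinders. This gives (i). The loss, and the
$C^0$ change of the metric on $P$ in these last steps, are as small as we
wish.

Let $o$ be the pole $r=0$, let $o_i$ be the point $(x,y)=(0,b)$ of $c_i$
near $o$, and let $D=r$. Then (ii) holds for small $b$. On the half of
$c_i$ containing $o_i$ we have $D=r_1+(u^2+b^2\zeta(u)^2)^{1/2}$, and the
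other half is its mirror image. This gives (iii).

Up to area $O(b)$, the surface $P$ consists of three lunes of angle
$1/100$, whose total area is at most $\frac3{100}\cdot2\pi\cdot3<0.6$.
So $P$ has area less than $1$. Let $Q$ be the disc bounded by $c_1$ and
containing $P$. Suppose that $Q$ has a simple short chord orthogonal to
$c_1$ at both ends. A geodesic entering a flat cylinder runs straight
through it, so the chord lies in $P$. It either cuts a disc off $P$ or
separates $c_2$ from $c_3$. In the first case the disc has total
curvature $\pi$ by Gauss--Bonnet, which is impossible as $K<1$ and the
area is less than $1$. In the second case the chord meets the arc
$r=\pi$ of the lune between $c_2$ and $c_3$. A path in $P$ from $c_1$ to
this arc must leave the region $2\delta\leq r\leq2\pi-2\delta$, so it has
length greater than $1$. This is again a contradiction.

Thus \eqref{eq:hess} holds on $Q$, and gives
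$\Hess\sin\varrho\geq-(\sin\varrho)h$ on $\{\varrho\leq1\}$. Along any
short chord of $Q$, the function $\psi=\sin\varrho$ satisfies
$\psi''+\psi\geq0$, vanishes at the ends and is positive in between. By
Sturm comparison the chord has length at least $\pi$, which is absurd.
The same argument applies to $c_2$ and $c_3$, proving (iv).
\end{proof}

Let $m\geq10$ be an integer and put $\eps=1/m$. We consider finite graphs
$\Gamma=(V,E)$ in which each vertex has three {\em ports}, numbered
$1,2,3$. An edge joins equally numbered ports of two vertices, and no
port is used twice. Unused ports are called {\em free}.

Given $P$ as in Lemma~\ref{lem:pants}, define a closed surface
$\Sigma(\Gamma)$, with $K<1$, as follows. Take a copy $P_v$ of $P$ for
each vertex $v$. For an edge joining ports numbered $i$, attach the flat
cylinder $c_i\times[0,2\eps]$ by the identity at both ends. At each free
port attach the long cylinder and the disc of Lemma~\ref{lem:pants}.

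\begin{Thm}\label{thm:graphs}
For every $m\geq10$ there is a connected graph $\Gamma$ as above, with
girth greater than $m$ and $|E|>\frac54|V|$, which has the following
property. For any $P$ as in Lemma~\ref{lem:pants}, there is an
$A$-deformation of loss less than $1$ from the round $3$-sphere of radius
$2$ to a metric with a neck over $\Sigma(\Gamma)$.
\end{Thm}
\begin{proof}
Apply Lemma~\ref{lem:neck} to the equator, and then
Lemmas~\ref{lem:slow} and \ref{lem:pants}. This gives such a deformation
for the graph with one vertex and no edges.

Suppose that we have one for a connected graph $\Gamma$ of girth greater
than $m$, and that $|E|\leq\frac54|V|$. There are at least $|V|/2$ free
ports, so at least $|V|/6$ vertices have one. Choose a maximal set of
these vertices with pairwise distances greater than $m$, and let
$\mathcal S$ consist of one free port at each of them. Balls of radius
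$m$ have at most $3\cdot2^m$ vertices, so
\[
|\mathcal S|\geq|V|/(18\cdot2^m).
\]
Let $\Gamma'$ consist of two copies of $\Gamma$, with a new edge joining
the two copies of each port in $\mathcal S$. It is connected. A cycle
using a new edge contains a path in one copy between two distinct chosen
vertices, so the girth is still greater than $m$.

Cut the long cylinder at each port of $\mathcal S$ at distance $\eps$
from its pair of pants, and discard the outer part. The remaining surface
$Q\subset\Sigma(\Gamma)$ has double $\Sigma(\Gamma')$. Suppose that $Q$
has a short chord. It runs straight through each cylinder that it enters,
so it avoids the remaining long cylinders. By Lemma~\ref{lem:pants}(iv),
it never leaves a pair of pants through the port by which it entered. It
therefore traces a walk without backtracking, with at most $m$ edges,
from a port of $\mathcal S$ to a port of $\mathcal S$. The walk has at
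least one edge, as no vertex carries two ports of $\mathcal S$. Its ends
coincide by the choice of $\mathcal S$, and this contradicts the girth
bound.

Lemma~\ref{lem:double} now extends the deformation to one for $\Gamma'$,
with total loss still less than $1$. The ratio $|E|/|V|$ has increased by
at least $1/(36\cdot2^m)$, so it exceeds $5/4$ after finitely many steps.
\end{proof}

\section{Twisted double covers}

A {\em signing} $\nu:E\to\{\pm1\}$ defines a double cover $\Gamma^\nu$ of
$\Gamma$, as in \cite{BL}. Its vertex set is $V\times\{\pm1\}$, and
$(v,a)$ is joined to $(w,\nu(vw)a)$ for each edge $vw$. Let $d_\nu$ be
its graph metric. The next lemma uses the random hyperplane rounding of
Goemans and Williamson \cite{GW}.

\begin{Lem}\label{lem:sign}
If $|E|>\frac54|V|$, there is a signing $\nu$ with the following
property. For any nonzero vectors $(a_v)_{v\in V}$ in a real Hilbert
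space, some edge $vw$ satisfies $\angle(a_v,\nu(vw)a_w)\geq\pi/50$.
\end{Lem}
\begin{proof}
At most $2^{|V|}$ signings have the form $vw\mapsto s(v)s(w)$ with
$s:V\to\{\pm1\}$. The binary entropy of $1/50$ is less than $1/5$, so at
most $2^{|V|+|E|/5}<2^{|E|}$ signings differ from one of these on at most
$|E|/50$ edges. Let $\nu$ be any other signing.

Take $s(v)=\operatorname{sign}\langle a_v,Z\rangle$, where $Z$ is a
standard Gaussian vector in the span of the $a_v$. The probability that
$s(v)s(w)\neq\nu(vw)$ is $\angle(a_v,\nu(vw)a_w)/\pi$. By the choice of
$\nu$, the average of these probabilities over the edges is at least
$1/50$.
\end{proof}

\begin{Thm}\label{thm:twist}
Let $m$ and $\Gamma$ be as in Theorem~\ref{thm:graphs}, and let $\nu$ be
a signing. There is an $A$-deformation of loss less than $2$ from the
round $3$-sphere of radius $2$ to a metric $g$, and a map
$z:V\times\{\pm1\}\to S^3$, such that for all vertices $p,q$ of
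$\Gamma^\nu$
\[
\min\{1,\eps d_\nu(p,q)\}\leq d_g(z(p),z(q))\leq6\eps d_\nu(p,q).
\]
\end{Thm}
\begin{proof}
We expand the metric in all directions except along the edges, and twist
the negative edges as we do so.

{\em Step 1: a model for the twist.}
Choose a smooth function $\omega(x)$ supported in $[\eps/2,3\eps/2]$ with
integral $\pi$, and $0<\delta<1$ with $\delta\max|\omega|\leq1$. Let
$\psi$ be a cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.
For $\eta>0$ and $\lambda\geq1$ put $\Lambda_1=e^{1/\eta}$ and
\[
\tau_\lambda(\rho)=\eta\int_1^{\min\{\lambda,\Lambda_1\}}
\psi(t\rho/\delta)\,\frac{dt}t.
\]
With polar coordinates $(\rho,\alpha)$ on $\R^2$, consider the metrics
\begin{equation}\label{eq:twist}
k_\lambda=dx^2+\lambda^2\bigl(d\rho^2+
\rho^2(d\alpha+\tau_\lambda(\rho)\omega(x)dx)^2\bigr)
\end{equation}
on $\R\times\R^2$. They are smooth, since $\tau_\lambda$ is constant near
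$\rho=0$. Also $\tau_1=0$, and $\tau_\lambda(\rho)=0$ for
$\rho\geq\delta$.

Put $r=\lambda\rho$ and regard $\tau=\tau_\lambda$ as a function of $r$.
It is constant for $r\leq\delta/2$, so $k_\lambda$ is flat there.
Differentiating under the integral gives
$|r\tau'|+|r^2\tau''|\leq C\eta$, with $C$ depending only on $\psi$. Near
a point with $r=r_0\geq\delta/2$, use the coordinate
$y=r_0(\alpha+\tau(r_0)\int_0^x\omega)$. Then
\[
k_\lambda=dx^2+dr^2+
\Bigl(\frac r{r_0}dy+r\bigl(\tau(r)-\tau(r_0)\bigr)\omega(x)dx\Bigr)^2.
\]
Without the last summand in the bracket this metric is flat, and the
$2$-jet of that summand at the point is $O(\eta)$. Hence the curvature is
$O(\eta)$, with a constant depending only on $\delta,\omega,\psi$. Fix
$\eta$ so that $K(k_\lambda)<1$ for all $\lambda\geq1$.

The only term of $\partial_\lambda k_\lambda$ which need not be
nonnegative is
\[
2\lambda\rho\,(\partial_\lambda\tau_\lambda)\,\omega\,dx\cdot
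\lambda\rho(d\alpha+\tau_\lambda\omega dx).
\]
It vanishes for $\lambda>\Lambda_1$. For $\lambda<\Lambda_1$ it is
supported where $\lambda\rho\leq\delta$, and
$|\partial_\lambda\tau_\lambda|\leq\eta/\lambda$. The forms $dx$ and
$\lambda\rho(d\alpha+\tau_\lambda\omega dx)$ are orthonormal, so
$\lambda\partial_\lambda k_\lambda\geq-\eta k_\lambda$. With the
parametrisation $\lambda=\Lambda_1^t$, the loss on $[1,\Lambda_1]$ is
therefore at most $1$. There is no loss afterwards.

Put $\Lambda=6\Lambda_1/\delta$, so that $\tau_\Lambda(\rho)=1$ for
$\rho\leq3/\Lambda$. All choices so far depend only on $m$.

{\em Step 2: the deformation.}
Choose $P$ with $b_0=\eps/\Lambda$, and let $g_1$ be the metric given by
Theorem~\ref{thm:graphs}, with its neck lengthened to
$\Sigma(\Gamma)\times(-10,10)$. Over each edge cylinder lies a flat
{\em box} $c_i\times[0,2\eps]\times(-10,10)$ with coordinates
$(u,x,\theta)$.

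Let $\xi(x)$ be a cutoff which vanishes near $0$ and $2\eps$ and equals
$1$ on $[\eps/\Lambda,2\eps-\eps/\Lambda]$. Let $\chi(\theta)$ be a
cutoff supported in $(-10,10)$, equal to $1$ on $[-1,1]$, with
$|\chi''|\leq1$. For $1\leq\lambda\leq\Lambda$ put
$g_\lambda=\lambda^2g_1$ outside the boxes, and in each box put
\[
g_\lambda=\lambda^2(du^2+d\theta^2)+\mu^2dx^2,\qquad
\mu=\lambda-(\lambda-1)\xi(x)\chi(\theta)\geq1.
\]
This path is smooth and nondecreasing. The Hessian of $\mu$ for the
metric $\lambda^2(du^2+d\theta^2)$ has norm at most
$(\lambda-1)/\lambda^2<1$, so $K(g_\lambda)<A$ by \eqref{eq:lapse}.

In the box of each edge with $\nu=-1$, let $(\rho,\alpha)$ be polar
coordinates in the $(u,\theta)$-plane. On the tube $\rho\leq\delta$,
$\eps/2\leq x\leq3\eps/2$ we have $\mu=1$, and there we replace
$g_\lambda$ by \eqref{eq:twist}. By Step~1 this is an $A$-deformation of
loss at most $1$. Let $g=g_\Lambda$.

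{\em Step 3: distances.}
Let $z(v,a)$ be the point $(o,a/\Lambda)$ of $P_v\times(-10,10)$. In the
part $\rho<3/\Lambda$ of a twisted box, rotate the coordinates
$(u,\theta)$ by replacing $\alpha$ with $\alpha+\int_0^x\omega$. In the
new coordinates, which we use from now on, the metric is
$\Lambda^2(du^2+d\theta^2)+\mu^2dx^2$, just as in an untwisted box. They
agree with the old coordinates at $x=0$ and are their negatives at
$x=2\eps$.

Starting at $z(v,a)$, go to $o_i$ at constant height, cross the box of an
edge $vw$ with $(u,\theta)$ constant, and go on to $o$ in $P_w$. This
path ends at $z(w,\nu(vw)a)$. Its length is at most
$2\Lambda b_0+\int\mu\,dx\leq6\eps$, which proves the upper bound.

Extend the function $D$ of Lemma~\ref{lem:pants}(iii) over the cylinders
as a function of $u$ alone. Since it is even, $D$ and $|\theta|$ remain
continuous across the ends of the twisted boxes. Let $U$ be the set,
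lying over the pants and cylinders, on which
\[
D<2/\Lambda\qquad\text{and}\qquad0<|\theta|<2/\Lambda.
\]
In a box these inequalities imply $\rho<2\sqrt2/\Lambda<3/\Lambda$, so
$U$ is well defined. Along paths in $U$, the functions $D$ and $|\theta|$
are Lipschitz with constants $2/\Lambda$ and $1/\Lambda$. At $z(v,a)$
their values are $0$ and $1/\Lambda$, and the long cylinders now have
length $3\Lambda$. Hence a path of length $\ell<1$ starting at $z(p)$
stays in $U$.

Each complete crossing of the box of an edge $e$ has length at least
$2\eps$ and multiplies the sign of $\theta$ by $\nu(e)$. Between visits
to the pants, the sign changes in no other way. So if the path ends at
$z(q)$, then $d_\nu(p,q)\leq\ell/2\eps$. This proves the lower bound.
\end{proof}

\section{Hadamard manifolds of infinite asymptotic dimension}

\begin{Lem}\label{lem:cone}
Let $g$ be obtained from the round $3$-sphere of radius $2$ by an
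$A$-deformation of loss less than $2$, and let $L>1$. There is a complete
metric on $\R^4$ with $K\leq-1$ such that:
\begin{enumerate}
\item[(i)] it contains a shell $([1,L]\times S^3,du^2+j(u)^2g)$, where
$\frac12e^u\leq j(u)\leq9\sqrt A\,e^u$;
\item[(ii)] the complement of a compact ball containing this shell is
isometric to the complement of a ball in the hyperbolic space of
curvature $-4$.
\end{enumerate}
\end{Lem}
\begin{proof}
If a path $g_t$ has loss $a$, then $e^{at}g_t$ is nondecreasing. Rescale
the successive pieces of the deformation in this way, multiply by $A$,
and reparametrise each piece to be stationary near its ends. We obtain a
smooth nondecreasing path $\gamma_t$, $0\leq t\leq1$, with $K<1$. Here
$\gamma_0$ is round of radius $R_0=2\sqrt A$, and $\gamma_1=c^2g$ with
$1\leq c\leq e\sqrt A$.

Put $\hat\gamma_t=e^{2t}\gamma_t$ and
$B=\frac12\hat\gamma_t^{-1}\partial_t\hat\gamma_t$. Then $B\geq I$, and
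$K(\hat\gamma_t)\leq1-c_1$ for some $c_1>0$. For small $\delta>0$
consider
\[
G=dr^2+r^2\hat\gamma_{\delta\log r},\qquad1\leq r\leq R_1=e^{1/\delta}.
\]
In \eqref{eq:radial} we have $W=(I+\delta B)/r$, and so
\[
\partial_rW+W^2=r^{-2}\bigl(\delta B+\delta^2(B^2+\partial_tB)\bigr),
\qquad|\nabla W|=O(\delta r^{-2}).
\]
Thus, with $C$ independent of $\delta$, the curvature of the plane in
\eqref{eq:radial} is at most
\[
r^{-2}\bigl(-c_1a^2-(\delta-C\delta^2)b^2+C\delta|ab|\bigr).
\]
This is negative for small $\delta$. Fix such a $\delta<1/20$.

Near $r=1$ we have $G=dr^2+f^2g_{S^3}$, where $g_{S^3}$ is the unit round
metric and $f=R_0r^{1+\delta}$. Since $1<f(1)<f'(1)$, we can extend $f$
to $[0,1]$ so that $f=\sinh r$ near $0$ and $f''>0$ for $r>0$. This gives
a smooth metric of negative curvature on the closed ball $r\leq R_1$.
Near its boundary, $G=dr^2+f^2\gamma_1$ with $f=r^{1+\delta}$, and
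$f'(R_1)=e(1+\delta)\in(2,3)$.

Multiply $G$ by a small constant, so that $K<-1$ on the ball and $f<1$ on
its boundary. We rescale $r$ accordingly; the boundary value of $f'$ does
not change. Now $f''>f$ at the boundary. Extend $f$ smoothly, keeping
$f''\geq f$, so that $f''=f$ from a slightly larger radius $r_0$ on, with
$f(r_0)\leq1$ and $2\leq f'(r_0)\leq3$. Then \eqref{eq:warp} holds, and
\[
2\sinh u\leq f(r_0+u)\leq3e^u\qquad(u\geq0).
\]
This gives (i), with $j(u)=cf(r_0+u)$.

To obtain (ii) we make three changes beyond $r_0+L$. First replace $f$ by
$f\vee c_2e^{3r/2}$, with $c_2>0$ so small that nothing changes near
$r_0+L$. This preserves \eqref{eq:warp}, and the new function equals
$c_2e^{3r/2}$ for large $r$.

Next choose any smooth path $h_t$ from $c_2^2\gamma_1$ to $g_{S^3}$,
stationary near its ends, and continue with
$dr^2+e^{3r}h_{\delta'(r-r_2)}$. By \eqref{eq:radial}, its curvature
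tends uniformly to $-9/4$ as $\delta'\to0$ and $r_2\to\infty$. So we can
reach the metric $dr^2+e^{3r}g_{S^3}$ keeping $K\leq-1$.

Finally replace $e^{3r/2}$ by $e^{3r/2}\vee\frac12\sinh(2(r-r_3))$, with
$r_3$ large. This preserves \eqref{eq:warp}, and the new function equals
$\frac12\sinh(2(r-r_3))$ for large $r$.
\end{proof}

\begin{Thm}\label{thm:main}
For every $n\geq4$ there is a Hadamard $n$-manifold $M$, of sectional
curvature at most $-1$, which does not coarsely embed in Hilbert space.
In particular, $\asdim M=\dimAN M=\infty$.
\end{Thm}
\begin{proof}
First let $n=4$. For each $m\geq10$ take the graph $\Gamma$ of
Theorem~\ref{thm:graphs}, the signing $\nu$ of Lemma~\ref{lem:sign}, and
the metric $g$ and map $z$ of Theorem~\ref{thm:twist}. Let $M_m$ be the
manifold of Lemma~\ref{lem:cone}, with $L=2\log m$.

Remove from the hyperbolic part of $M_m$ two open half-spaces, at
distance at least $1$ from each other and from the compact ball in (ii).
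What remains is simply connected, and is bounded by two totally geodesic
hyperbolic hyperplanes with hyperbolic neighbourhoods. Glue these pieces
in a chain, and close the first free end with a half-space. The result
$M$ is smooth and simply connected, and has $K\leq-1$. It is complete,
since each piece is complete and crossing a piece takes length at least
$1$. Thus $M$ is a Hadamard manifold containing all the shells.

Fix $m$, and place the points $z(p)$ on the level $u=\log m$ of the
$m$-th shell. We claim that for $p\neq q$
\begin{equation}\label{eq:final}
\tfrac12\log\min\{m,d_\nu(p,q)\}\leq d_M(z(p),z(q))
\leq54\sqrt A\,d_\nu(p,q).
\end{equation}
The upper bound follows from Theorem~\ref{thm:twist}, since
$j(\log m)\leq9\sqrt A/\eps$. For the lower bound we may assume that
$\ell=d_M(z(p),z(q))\leq\frac12\log m$. A shortest path then stays in the
part of the shell where $j\geq\frac12me^{-\ell}$. Projecting it to $S^3$
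gives
\[
\min\{m,d_\nu(p,q)\}\leq m\,d_g(z(p),z(q))\leq2\ell e^\ell\leq e^{2\ell},
\]
which proves the claim.

A path in $\Gamma^\nu$ from $(v,1)$ to $(v,-1)$ projects to a closed walk
in $\Gamma$ which is not null-homotopic. Its length therefore exceeds
$m$. Now suppose that $\Phi$ is a coarse embedding of $M$ in Hilbert
space, and put
\[
a_v=\Phi(z(v,1))-\Phi(z(v,-1)).
\]
By \eqref{eq:final}, for all vertices $v$ and edges $vw$,
\[
\|a_v\|\geq\rho_-(\tfrac12\log m),\qquad
\|a_v-\nu(vw)a_w\|\leq2\rho_+(54\sqrt A).
\]
Since $A$ does not depend on $m$, the angles $\angle(a_v,\nu(vw)a_w)$
tend uniformly to $0$ as $m\to\infty$. This contradicts
Lemma~\ref{lem:sign}.

For larger $n$ we argue by induction. If $(M,G)$ is a Hadamard manifold
with $K\leq-1$, then by \eqref{eq:radial} so is
$(\R\times M,dr^2+\cosh^2r\,G)$, and it contains $M$ isometrically as the
level $r=0$.
\end{proof}

\begin{Cor}\label{cor:all}
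For $n\geq1$ the following are equivalent:
\begin{enumerate}
\item $n\leq3$;
\item every metric $n$-manifold with a convex geodesic bicombing has
finite Assouad--Nagata dimension;
\item every Hadamard $n$-manifold has finite asymptotic dimension;
\item every Hadamard $n$-manifold coarsely embeds in Hilbert space.
\end{enumerate}
\end{Cor}
\begin{proof}
For $n\leq3$, an $n$-manifold $X$ embeds in the $3$-manifold
$X\times\R^{3-n}$, so (1) implies (2) by Theorem~\ref{thm:three}. The
geodesics of a Hadamard manifold form a convex bicombing, so (2) implies
(3). By \cite[Theorem~43]{BD}, (3) implies (4). Finally, (4) implies (1)
by Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{PeS}

\bibitem[AT]{AT} G. Arzhantseva, R. Tessera, \emph{Relative expanders},
Geom. Funct. Anal. 25 (2015).

\bibitem[BH]{BH} C. B\"ar, B. Hanke, \emph{Local flexibility for open
partial differential relations}, Comm. Pure Appl. Math. 75 (2022).

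\bibitem[BD]{BD} G. Bell, A. Dranishnikov, \emph{Asymptotic dimension},
Topology Appl. 155 (2008); arXiv:math/0703766.

\bibitem[BL]{BL} Y. Bilu, N. Linial, \emph{Lifts, discrepancy and nearly
optimal spectral gap}, Combinatorica 26 (2006).

\bibitem[CG]{CG} J. H. Conway, C. McA. Gordon, \emph{Knots and links in
spatial graphs}, J. Graph Theory 7 (1983).

\bibitem[FJ]{FJ} F. T. Farrell, L. E. Jones, \emph{Negatively curved
manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989).

\bibitem[FP]{FP} K. Fujiwara, P. Papasoglu, \emph{Asymptotic dimension of
planes and planar graphs}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[GW]{GW} M. Goemans, D. Williamson, \emph{Improved approximation
algorithms for maximum cut and satisfiability problems using semidefinite
programming}, J. ACM 42 (1995).

\bibitem[G1]{G1} M. Gromov, \emph{Asymptotic invariants of infinite
groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

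\bibitem[G2]{G2} M. Gromov, \emph{Random walk in random groups}, Geom.
Funct. Anal. 13 (2003).

\bibitem[GT]{GT} M. Gromov, W. Thurston, \emph{Pinching constants for
hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[JL]{JL} M. J{\o}rgensen, U. Lang, \emph{Geodesic spaces of low
Nagata dimension}, Ann. Fenn. Math. 47 (2022); arXiv:2004.10576.

\bibitem[Ko]{Ko} T. Kondo, \emph{CAT(0) spaces and expanders}, Math. Z.
271 (2012).

\bibitem[LS]{LS} U. Lang, T. Schlichenmaier, \emph{Nagata dimension,
quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res.
Not. 2005, no. 58.

\bibitem[On]{On} P. Ontaneda, \emph{Riemannian hyperbolization}, Publ.
Math. IH\'ES 131 (2020).

\bibitem[PS]{PS} P. Papasoglu, E. Swenson, \emph{Asymptotic dimension of
3-dimensional CAT(0) manifolds}, arXiv:2609.01819.

\bibitem[PeS]{PeS} J. W. Peteranderl, S. Stadler, \emph{Linear
isoperimetric inequalities in cocompact Hadamard spaces},
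arXiv:2612.22848.

\bibitem[Sa]{Sa} H. Sachs, \emph{On a spatial analogue of Kuratowski's
theorem on planar graphs---an open problem}, Lecture Notes in Math. 1018,
Springer, 1983.

\bibitem[Sap]{Sap} M. Sapir, \emph{A Higman embedding preserving
asphericity}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Sh]{Sh} L. Shan, \emph{A class of metric spaces which do not
coarsely contain expanders}, Commun. Math. Res. 30 (2014).

\bibitem[St]{St} S. Stadler, \emph{CAT(0) spaces without linear filling
at the asymptotic rank}, arXiv:2609.33633.

\end{thebibliography}
\end{document}
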